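\documentclass[a4paper,leqno]{amsart}
\title{Smooth representations of completed Kac-Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kac-Moody groups, Hecke algebras, Bernstein decomposition, compact induction, algebraic K-theory}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\bfK}{\mathbf{K}}
\DeclareMathOperator{\Kgroup}{K}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
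\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\setlist[enumerate]{label=(\alph*),leftmargin=*,itemsep=1pt}

\begin{document}

\begin{abstract}
We prove a Bernstein decomposition for the smooth representations of completed Kac-Moody groups over finite fields. In indefinite type every irreducible representation either comes from a proper Levi factor, or is cuspidal and induced from a compact open subgroup. The algebraic K-theory of the Hecke algebra splits accordingly.
\end{abstract}

\maketitle

\section*{Introduction}
\refstepcounter{section}

Let $\calh(G)$ be the complex Hecke algebra of a td-group\footnote{A second countable, locally compact, totally disconnected group.} $G$. Its non-degenerate modules are the smooth representations of $G$. Bartels and L\"uck proved a Farrell--Jones type theorem for the K-theory of $\calh(G)$ when $G$ is a reductive $p$-adic group~\cite{BL}. With Witzel they extended it to all td-groups with a BN-pair in which $B$ is compact and open~\cite[Thm.~1.2, Cor.~1.3]{BLW}. If the Davis realization of the building is used as classifying space, their result says that
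\begin{equation}\label{eq:assembly}
 \hocolim_{J \text{ spherical}} \bfK(\calh(P_J)) \longrightarrow \bfK(\calh(G))
\end{equation}
is an equivalence of spectra. Here the $P_J$ are the standard parabolic subgroups. The main new examples in~\cite{BLW} are completed Kac-Moody groups.

For $p$-adic groups \eqref{eq:assembly} complements a detailed picture of the representations themselves. Their category splits into Bernstein blocks~\cite{Bernstein}. Irreducible cuspidal representations are expected to be compactly induced. This is a theorem in many cases~\cite{Fintzen,Weissman}, and it is one of the motivations named in~\cite{BL}. One would like to have such a picture for Kac-Moody groups. One would also like to evaluate the source of~\eqref{eq:assembly}, which involves all irreducible representations of the large profinite groups $P_J$.

Homological properties of smooth representations of Kac-Moody groups were studied by Hristova and Rumynin~\cite{HR}. Caprace, Lou\'e and Thom~\cite{CLT} recently described the irreducible unitary representations with a $B$-fixed vector. In rank two the group acts on a tree, which is the setting of the induction theorems in~\cite{Weissman,JW}. We know of no earlier block decomposition, and of no description of the cuspidal representations, for Kac-Moody groups of general type. This paper supplies both.

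Let $A$ be a generalized Cartan matrix with index set $S$. By a \emph{completed Kac-Moody group} we mean the scheme theoretic completion $G$ of a split Kac-Moody group of type $A$ over a finite field; see Section~\ref{sec:KM}. For $J \subseteq S$ the open subgroup $P_J$ has a compact unipotent radical $U^J$. The Levi factor $L_J=P_J/U^J$ is a group of the same kind, and it is finite if $J$ is spherical. All representations are smooth and complex. A representation is \emph{cuspidal} if its matrix coefficients have compact support.

\begin{theorem}\label{thm:main}
Let $G$ be a completed Kac-Moody group.
\begin{enumerate}
\item The category of representations of $G$ is a product of indecomposable blocks. Each block has a finitely generated projective generator. For each compact open subgroup only finitely many blocks contain a representation with a non-zero fixed vector.
\item Every irreducible cuspidal representation of $G$ is compactly induced from a subgroup $P_I$ such that all components of $I$ are of finite or affine type. If $A$ has no principal submatrix of affine type, then $P_I$ is compact.
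\end{enumerate}
\end{theorem}

Call a representation $V$ of $G$ \emph{primitive} if $V^{U^J}=0$ for all $J \subsetneq S$. In affine type this means positive depth, and such representations need not be cuspidal. Indefinite type behaves differently.

\begin{theorem}\label{thm:indefinite}
Let $A$ be indecomposable of indefinite type. Every representation of $G$ is the direct sum of a primitive representation and of a representation $V$ that is generated by the subspaces $V^{U^J}$ with $J \subsetneq S$. Primitive representations are semisimple. Every irreducible primitive representation is cuspidal and compactly induced from a compact subgroup $P_I$.
\end{theorem}

The inducing data are canonical, and Proposition~\ref{prop:primitive} says exactly which ones occur. So it classifies the set $\Prim(G)$ of irreducible primitive representations in terms of representations of finite groups. If $A$ has no principal submatrix of affine type, then Proposition~\ref{prop:component} describes all remaining representations as modules over algebras of Iwahori--Hecke type. For K-theory we obtain the following formula.

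\begin{theorem}\label{thm:K}
Let $A$ be indecomposable of indefinite type. Compact induction defines an equivalence
\[
 \hocolim_{J \subsetneq S} \bfK(\calh(L_J)) \;\vee \bigvee_{\Prim(G)} \bfK(\IC) \xrightarrow{\;\simeq\;} \bfK(\calh(G)).
\]
In particular $\Kgroup_0(\calh(G)) \cong \colim_{J \subsetneq S} \Kgroup_0(\calh(L_J)) \oplus \IZ[\Prim(G)]$.
\end{theorem}

If all proper subsets of $S$ are spherical, the first summand only involves finitely many finite groups of Lie type. We also get the Kac-Moody version of a theorem of Borel~\cite{Borel}.

\begin{corollary}
Let $G$ be a completed Kac-Moody group. The representations generated by their $B$-fixed vectors form a direct factor of the category of all representations. It is equivalent to the category of modules over the Iwahori--Hecke algebra, and admissible representations correspond to finite dimensional modules.
\end{corollary}

\begin{proof}
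Apply Proposition~\ref{prop:component} to the trivial representation of $L_\emptyset$.
\end{proof}

Our approach imitates the theory of depth of Moy and Prasad~\cite{MP}, with the Tits cone in place of an apartment. An interior point $x$ of the cone determines a compact open subgroup $U_x$, built from the roots $\alpha$ with $\alpha(x)>1$. Given $V$, we minimize the characteristic function $\varphi$ of the cone~\cite{Vinberg} over the points with $V^{U_x}\neq 0$. In affine type the minimum is the usual depth. In indefinite type the cone contains no line and $\varphi$ is strictly convex. The minimizer is then unique, like Kempf's optimal cocharacter~\cite{Kempf}, and this forces an irreducible $V$ to be induced from its stabilizer.

The identity for idempotents that turns convexity into orthogonality is modelled on~\cite{MS}. The representations we find resemble the epipelagic ones of~\cite{RY}, but they occur at arbitrarily large depth and exhaust the primitive ones. The treatment of Levi factors follows Howlett--Lehrer~\cite{HL} and Morris~\cite{Morris}. We do not address the compact induction problem for affine $A$, which is essentially the classical problem over a local function field.

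We work with axioms, which are verified for Kac-Moody groups in Proposition~\ref{prop:KM}. Theorem~\ref{thm:main} then follows from Propositions~\ref{prop:blocks} and~\ref{prop:cuspidal}, Theorem~\ref{thm:indefinite} from Propositions~\ref{prop:primitive} and~\ref{prop:blocks}, and Theorem~\ref{thm:K} from Proposition~\ref{prop:K}.

\section{The Tits cone}\label{sec:cone}

Let $Q$ be the root lattice of $A$, with simple roots $\alpha_i$ for $i\in S$. Let $\Delta \subset Q$ be the set of all real and imaginary roots, and $\Delta^+$ the set of positive ones. We identify $S$ with the set of simple reflections in the Weyl group $W$. For $J \subseteq S$ we put $\Pi_J=\{\alpha_j \mid j\in J\}$, $\Delta_J=\Delta\cap\IZ\Pi_J$ and $W_J=\langle J\rangle$. The \emph{components} of $J$ are those of its Dynkin diagram. A component is called \emph{infinite} if it is of affine or indefinite type, and $J$ is \emph{spherical} if it has no infinite component.

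Let $E=\Hom(Q,\IR)$ and $C=\{x\in E \mid \alpha_i(x)\geq 0 \text{ for all } i\}$. For $x \in C$ put $I(x)=\{i \mid \alpha_i(x)=0\}$. The Tits cone is $\calt=WC$. We use the following facts~\cite[Prop.~3.12]{Kac}. The chamber $C$ meets every $W$-orbit in $\calt$ exactly once, and the stabilizer of $x\in C$ is $W_{I(x)}$. A point lies in $\calt$ if and only if only finitely many positive roots are negative on it, so $\calt$ is a convex cone. A point $x\in C$ lies in the interior $\calt^\circ$ if and only if $I(x)$ is spherical. The set
\[
 W_JC=\{x\in\calt \mid \alpha(x)\geq 0 \text{ for all } \alpha\in\Delta^+\setminus\Delta_J\}
\]
is convex as well.

\begin{lemma}\label{lem:segment}
Let $x\in C$ and $y\in W_JC$ be distinct. Let $z\neq x$ be a point of the segment $[x,y]$ that is sufficiently close to $x$. Then $z\in W_{J\cap I(x)}C$, and the stabilizer of $z$ is the intersection of the stabilizers of $x$ and $y$.
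\end{lemma}

\begin{proof}
Only finitely many roots have strictly opposite signs on $x$ and $y$. So all roots have constant sign on a short initial piece $(x,x']$ of the segment. This piece therefore lies in a single facet $uF$, with $F$ an open face of $C$ and $u\in W_J$. Since $x\in uC$, the element $u$ fixes $x$, so $u\in W_{J\cap I(x)}$. The stabilizer of $z$ fixes $uF$ pointwise, and hence fixes $x$ and $y$.
\end{proof}

Suppose for the moment that $A$ is indecomposable and not of finite type. We define a function $\varphi\colon\calt^\circ\to(0,\infty)$. In affine type $\calt=\{\delta>0\}\cup\{0\}$, where $\delta$ is the smallest positive imaginary root~\cite[Prop.~5.8]{Kac}, and we set $\varphi(x)=1/\delta(x)$. In indefinite type we set
\[
 \varphi(x)=\int_{\calt^*}e^{-\xi(x)}\,d\xi, \qquad \calt^*=\{\xi\in Q\otimes\IR \mid \xi\geq 0 \text{ on } \calt\}.
\]
The Lebesgue measure is normalized so that $Q$ has covolume one.

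For general $A$, both $E$ and $\calt$ are products over the components $c$ of $S$. Let $S'$ be a union of infinite components. Let $Y\subseteq\calt$ be the set of all $x$ with $x_c\in\calt_c^\circ$ for $c\subseteq S'$ and $x_c=0$ for all other $c$. On $Y$ we define $\varphi(x)=\sum_{c\subseteq S'}\varphi_c(x_c)$. We put $D=Y\cap C$ and
\[
 D_t=\{x\in D \mid \varphi(x)\leq t \text{ and } \alpha_i(x)\leq 1 \text{ for all } i\}.
\]
For $x\in D$ the set $I(x)$ is the union of $S\setminus S'$ and a spherical subset of $S'$.

\begin{lemma}\label{lem:phi}\
\begin{enumerate}
\item The function $\varphi$ is finite, smooth, convex and $W$-invariant. It is strictly convex if all components of $S'$ are of indefinite type.
\item Let $x\in Y$, and let $y\in\calt$ be non-zero with $y_c=0$ for $c\not\subseteq S'$. Then $x+y\in Y$ and $\varphi(x+y)<\varphi(x)$.
\item The sets $D_t$ are compact.
\item For $x\in D$ and $r\geq 0$ only finitely many positive $\alpha\in\Delta_{S'}$ satisfy $\alpha(x)\leq r$.
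\end{enumerate}
\end{lemma}

\begin{proof}
We may treat one component at a time and assume $S'=S$. View the height function as a point $\hgt \in E$. Then $x-\epsilon\hgt\in\calt$ for small $\epsilon>0$, which gives~(d). In affine type the other statements are clear.

Let $A$ be indefinite. By~\cite[Thm.~4.3]{Kac} the open set
\begin{equation}\label{eq:antidominant}
 \Big\{\xi=\sum n_i\alpha_i \;\Big|\; n_i>0 \text{ and } \langle\xi,\alpha_i^\vee\rangle<0 \text{ for all } i\Big\}
\end{equation}
is not empty. For $\xi$ in this set and $w\in W$, the difference $w\xi-\xi$ is a non-negative combination of simple roots. So $\xi\in\calt^*$, and $\calt^*$ has interior points.

For $x$ in a compact subset of $\calt^\circ$ we have $\xi(x)\geq \epsilon|\xi|$ on $\calt^*$, for some $\epsilon>0$. Hence $\varphi$ is finite and smooth. It is invariant because $W$ preserves $\calt^*$ and the measure. If $y\neq 0$, then $\xi(y)\neq 0$ for almost all $\xi$. This gives strict convexity and~(b).

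If $x$ is a boundary point of $\calt$, then some non-zero $\xi_0\in\calt^*$ vanishes on $x$. As $\calt^*+\IR_{\geq 0}\xi_0\subseteq\calt^*$, the integral diverges at $x$. By Fatou's lemma $\{\varphi\leq t\}$ is closed in $E$, and~(c) follows.
\end{proof}

\section{Root filtrations and optimal points}\label{sec:optimal}

A set $\Psi\subseteq\Delta$ is \emph{closed} if it contains all roots $m\alpha+n\beta$ with $\alpha,\beta\in\Psi$ and integers $m,n\geq 1$. A set $\Psi\subseteq\Delta^+$ is an \emph{ideal} if this holds for all $\alpha\in\Psi$ and $\beta\in\Delta^+$.

Let $G$ be a td-group with a BN-pair $(B,N)$ with Weyl group $(W,S)$, such that $B$ is compact and open. Put $T=B\cap N$. For $w\in W$ we write $n_w$ for a lift to $N$. The subgroup $P_J=BW_JB$ is open, and it is compact if $J$ is spherical. As $G$ is generated by compact subgroups, it is unimodular.

Until the end of Section~\ref{sec:K} we assume that $G$ has a \emph{root filtration}. By this we mean a family of closed subgroups $U_\Psi\subseteq B$, indexed by the closed sets $\Psi\subseteq\Delta^+$, with the following properties, where $U=U_{\Delta^+}$.
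\begin{enumerate}[label=(R\arabic*)]
\item\label{R:lattice} $B=TU$, $U_\emptyset=1$ and $U_\Psi\cap U_{\Psi'}=U_{\Psi\cap\Psi'}$. If $\Psi\cup\Psi'$ is closed, then $U_\Psi U_{\Psi'}=U_{\Psi\cup\Psi'}$.
\item\label{R:normal} If $\Psi$ is an ideal, then $U_\Psi$ is normal in $U$. The $U_\Psi$ with $\Delta^+\setminus\Psi$ finite are open and form a neighborhood basis of the unit.
\item\label{R:conj} If $w\Psi\subseteq\Delta^+$, then $n_wU_\Psi n_w^{-1}=U_{w\Psi}$ for every lift $n_w$.
\item\label{R:cap} $U\cap n_wBn_w^{-1}=U_{\Delta^+\cap w\Delta^+}$.
\end{enumerate}

For a closed set $\Psi\subseteq w\Delta^+$ put $U_\Psi=n_wU_{w^{-1}\Psi}n_w^{-1}$. By~\ref{R:conj} this does not depend on $w$. For $x\in\calt$ and $r\geq 0$ we can therefore define
\[
 U_{x,r}=U_{\{\alpha\in\Delta \,\mid\, \alpha(x)>r\}}, \qquad U_x=U_{x,1}.
\]
We have $n_wU_{x,r}n_w^{-1}=U_{wx,r}$. If $x\in C$, then the defining set of roots is a $W_{I(x)}$-invariant ideal, so $U_{x,r}$ is normal in $P_{I(x)}$. We write $e_{x,r}$ for averaging over the compact group $U_{x,r}$. This operator acts on representations, and on $\calh(G)$ from both sides.

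Put $U^J=U_{\Delta^+\setminus\Delta_J}$. Thus $U^{I(x)}=U_{x,0}$ for $x\in C$, and $U^JU^K=U^{J\cap K}$. By~\ref{R:lattice} the group $U_{\Delta^+\cap\Delta_J}$ maps isomorphically onto $U/U^J$. It follows that $L_J=P_J/U^J$ inherits a BN-pair and a root filtration, for the submatrix of $A$ given by $J$. So everything we prove for $G$ also holds for $L_J$.

\begin{lemma}\label{lem:factor}
For $x,y\in\calt$ and $r,r'\geq 0$ we have
\[
 e_{x,r}\,e_{y,r'}=e_{x,r}\,e_{x+y,r+r'}\,e_{y,r'}.
\]
In particular $e_{x,r}e_{y,r}=e_{x,r}e_{z,r}e_{y,r}$ for all $z\in[x,y]$.
\end{lemma}

\begin{proof}
The closed set $\Psi=\{\alpha \mid \alpha(x+y)>r+r'\}$ lies in some $w\Delta^+$. It is the union of its closed subsets defined by $\alpha(x)>r$ and by $\alpha(y)>r'$. So~\ref{R:lattice} gives $U_{x+y,r+r'}\subseteq U_{x,r}U_{y,r'}$, which implies the first formula. The second follows since $U_{tx,tr}=U_{x,r}$ for $t>0$.
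\end{proof}

Fix $r\geq 0$, a subset $Z\subseteq C$ and a function $f\colon Z\to\IR$. Let $V$ be a representation of a standard parabolic subgroup. We call $x\in Z$ \emph{optimal} for $V$ if $e_{x,r}V\neq 0$, and $e_{z,r}V=0$ for all $z\in Z$ with $f(z)<f(x)$. We say that $(Z,f)$ is \emph{(strictly) $J$-convex} if $W_JZ$ is convex and the $W_J$-invariant extension of $f$ to this set is (strictly) convex.

\begin{lemma}\label{lem:optimal}
Let $(Z,f)$ be $J$-convex. Let $x\in Z$ and $I=J\cap I(x)$.
\begin{enumerate}
\item If $x$ is optimal for an irreducible representation $\sigma$ of $P_I$, then it is optimal for $\cind_{P_I}^{P_J}\sigma$.
\item Let $(Z,f)$ be strictly $J$-convex. Then an irreducible representation of $P_J$ has at most one optimal point. Compact induction is a bijection between the isomorphism classes of those irreducible representations of $P_I$ and of $P_J$ for which $x$ is optimal. Its inverse is $V\mapsto e_{x,r}V$.
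\end{enumerate}
\end{lemma}

\begin{proof}
We omit $r$ from the notation. Recall that $B$ commutes with $e_y$ for $y\in C$.

(a) As $U_{x,r}$ is normal in $P_I$, we have $e_x\sigma=\sigma$. Let $y\in Z$ with $f(y)<f(x)$. We must show $e_yg\sigma=0$ for $g\in P_J$. Write $g=bn_wb'$ with $b,b'\in B$ and $w\in W_J$, and put $y'=w^{-1}y$. Then $e_yg\sigma=bn_we_{y'}\sigma$.

Choose $z\in(x,y']$ close to $x$. By Lemma~\ref{lem:segment} we have $z=uz_0$ with $u\in W_I$ and $z_0\in Z$. Convexity gives $f(z_0)<f(x)$, so $e_z\sigma=n_ue_{z_0}\sigma=0$. By Lemma~\ref{lem:factor} we get $e_{y'}\sigma=e_{y'}e_ze_x\sigma=0$.

(b) Let $V$ be any representation of $P_J$, and let $x$ and $x'$ be optimal for $V$. We claim that for $g\in P_J$
\begin{equation}\label{eq:orthogonal}
 e_x\,g\,e_{x'}V\neq 0 \quad\Longrightarrow\quad x=x' \text{ and } g\in P_I.
\end{equation}
Indeed, write $g=bn_wb'$ as before. Then $e_xe_{wx'}V\neq 0$. By Lemma~\ref{lem:factor} the midpoint $z$ of $[x,wx']$ satisfies $e_zV\neq 0$. Since $z$ is $W_J$-conjugate to a point of $Z$, we get $f(z)\geq f(x)=f(wx')$. Strict convexity forces $x=wx'$. Hence $x=x'$ and $w\in W_I$, which proves the claim.

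If $V$ is irreducible, it is spanned by the subspaces $ge_{x'}V$. So~\eqref{eq:orthogonal} shows that the optimal point is unique.

Now consider a finite sum $v=\sum gv_g$ with $v_g\in e_xV$, where $g$ runs through representatives of $P_J/P_I$. By~\eqref{eq:orthogonal} we have $v_g=e_xg^{-1}v$. Therefore $\cind_{P_I}^{P_J}(e_xV)\to V$ is injective. If $V$ is irreducible, this map is an isomorphism and $e_xV$ is irreducible.

Conversely, let $V=\cind_{P_I}^{P_J}\sigma$ with $\sigma$ as in~(a). The formula for $v_g$ shows that $e_xV=\sigma$ and that every non-zero subrepresentation meets $\sigma$. So $V$ is irreducible.
\end{proof}

Unless stated otherwise, optimal points will refer to $r=1$, $Z=D$ and $f=\varphi$, for a given union $S'$ of infinite components. The pair $(D,\varphi)$ is $J$-convex for every $J$. It is strictly $J$-convex if all components of $S'$ are indefinite. We call a representation $V$ of $P_J$ \emph{positive along $S'$} if $V^{U^{S\setminus\{i\}}}=0$ for all $i\in S'$.

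\begin{lemma}\label{lem:existence}
Let $V$ be a non-zero representation of $P_J$.
\begin{enumerate}
\item If $V$ is positive along $S'$, then it has an optimal point. Every optimal point $x$ lies in $D_{\varphi(x)}$.
\item If $x$ is optimal for $V$ and $V$ is generated by $V^{U_x}$, then $V$ is positive along $S'$.
\item If $S'$ contains all infinite components, then $\bigcap_{x\in D_t}U_x$ is open for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in D$. By Lemma~\ref{lem:phi}(d) there is $\eta>0$ such that $\alpha(x)>1$ implies $\alpha(x)>1+\eta$. For $x'\in D$ close to $x$ we have $(1+\eta)x'-x\in C$, and hence $U_{x'}\supseteq U_x$. In the situation of~(c) each $U_x$ is open, by Lemma~\ref{lem:phi}(d) and~\ref{R:normal}. So~(c) follows from the compactness of $D_t$.

(a) The set $\Omega=\{x\in D \mid V^{U_x}\neq 0\}$ is closed in $D$ by the first paragraph. By~\ref{R:normal} it contains all sufficiently small multiples of a given point of $D$. If $x\in D$ and $\alpha_i(x)>1$, then $i\in S'$ and $U_x\supseteq U^{S\setminus\{i\}}$, so $x\notin\Omega$. Thus the sublevel sets of $\varphi$ on $\Omega$ are closed subsets of the compact sets $D_t$, and $\varphi$ attains its minimum on $\Omega$.

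(b) Let $i\in S'$, and choose $\omega\in C$ with $I(\omega)=S\setminus\{i\}$. We must show $e_{\omega,0}\,g\,e_{x,1}V=0$ for all $g\in P_J$. By the Bruhat decomposition it suffices to show $e_{w\omega,0}e_{x,1}V=0$ for $w\in W_J$. By Lemma~\ref{lem:factor} we may insert $e_{z,1}$ with $z=x+w\omega$. By Lemma~\ref{lem:phi}(b) we have $z\in W_JD$ and $\varphi(z)<\varphi(x)$. So $e_{z,1}V=0$.
\end{proof}

Now let $S'$ be the union of all infinite components. A \emph{primitive pair} $(x,\sigma)$ consists of a point $x\in D$ and an irreducible representation $\sigma$ of the finite group $P_{I(x)}/U_x$, taken up to isomorphism. We require that $x$ is optimal for $\sigma$, and that $\sigma^{U^{S\setminus\{i\}}}=0$ for all $i\notin S'$. We call $\varphi(x)$ the \emph{depth} of the pair and put
\[
 \pi(x,\sigma)=\cind_{P_{I(x)}}^G\sigma .
\]
This representation is isomorphic to $\calh(G)e$ for a self-adjoint idempotent $e\in\calh(P_{I(x)})$. In particular it is finitely generated and projective. We collect the results of this section.

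\begin{proposition}\label{prop:primitive}\
\begin{enumerate}
\item The representation $\pi(x,\sigma)$ is primitive and has $x$ as an optimal point. Every non-zero primitive representation receives a non-zero map from some $\pi(x,\sigma)$. The primitive pairs of depth at most $t$ give only finitely many pairs $(I(x),\sigma)$.
\item Suppose that $S$ has no affine component. Then $(x,\sigma)\mapsto\pi(x,\sigma)$ is a bijection from the set of primitive pairs to $\Prim(G)$. These representations are cuspidal, and every primitive representation is a direct sum of copies of them.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By Lemmas~\ref{lem:optimal}(a) and~\ref{lem:existence}(b), the point $x$ is optimal for $\pi(x,\sigma)$, and $\pi(x,\sigma)$ is positive along $S'$. Let $i\notin S'$. Then $P_{S'}$ normalizes $U^{S\setminus\{i\}}$. Since $G=P_{S'}P_{I(x)}$, the subspaces $g\sigma$ with $g\in P_{S'}$ span $\pi(x,\sigma)$, and averaging over $U^{S\setminus\{i\}}$ kills each of them. So $\pi(x,\sigma)$ is primitive.

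A non-zero primitive $V$ has an optimal point $x$. Any irreducible $\sigma\subseteq V^{U_x}$ gives a primitive pair and a non-zero map $\pi(x,\sigma)\to V$. The finiteness statement follows from Lemma~\ref{lem:existence}(a) and~(c).

(b) The bijection follows from~(a) and Lemma~\ref{lem:optimal}(b). Let $V$ be primitive, and let $V'$ be the sum of its irreducible subrepresentations. If $V/V'$ were non-zero, it would contain some $\pi(x,\sigma)$. This is projective and would lift to $V$, a contradiction.

It remains to see that $\pi(x,\sigma)=\calh(G)e$ is cuspidal. By irreducibility $e\calh(G)e=\IC e$. Let $H$ be a compact open subgroup, with idempotent $e_H$. Any $m$-dimensional subspace of $e_H\calh(G)e$ has a basis $v_1,\dots,v_m$ with $v_i^*v_j=\delta_{ij}e$. Then $e_H-\sum v_jv_j^*$ is a self-adjoint idempotent, so its value at the unit is non-negative. This gives $m\,e(1)\leq e_H(1)$, so $\calh(G)e$ is admissible. Hence every smooth functional on it is the $L^2$-pairing with an element of $\calh(G)e$, and all matrix coefficients have compact support.
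\end{proof}

\section{Harish-Chandra series}

Write $\calh=\calh(G)$. We regard $\calh(L_J)$ as the subalgebra of $U^J$-invariant functions with support in $P_J$. A \emph{basic pair} $(J,e)$ consists of $J\subseteq S$ and a self-adjoint idempotent $e\in\calh(L_J)$ such that $\pi=\calh(L_J)e$ is a primitive representation of $L_J$. Then $\calh e=\cind_{P_J}^G\pi$ and $\Hom_G(\calh e,\calh e')=e\calh e'$. Let $W(J,J')$ be the set of all $w\in W$ with $w\Pi_{J'}=\Pi_J$.

\begin{lemma}\label{lem:iota}
Let $w\in W(J,J')$ and $M=P_J\cap n_wP_{J'}n_w^{-1}$. The natural maps from $M$ to $L_J$ and, after conjugation by $n_w^{-1}$, to $L_{J'}$ are surjective and have the same kernel. The resulting isomorphism $\iota_w\colon L_{J'}\to L_J$ respects the BN-pairs and the root filtrations.
\end{lemma}

\begin{proof}
The group $M$ contains $T$, the lifts of $W_J$, and $U_{\Delta^+\cap\Delta_J}$ by~\ref{R:conj}. The images of these generate $L_J$.

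The element $w$ has minimal length in $wW_{J'}$. An element of $B$ that stabilizes the residue $n_wP_{J'}$ of the building fixes the projection of the base chamber to this residue. So $B\cap n_wP_{J'}n_w^{-1}\subseteq n_wBn_w^{-1}$. By~\ref{R:cap} and~\ref{R:lattice}, the kernel of $M\to L_J$ is $U_\Psi$ with $\Psi=(\Delta^+\cap w\Delta^+)\setminus\Delta_J$.

The same argument for $w^{-1}$ shows that $M\to L_{J'}$ is onto with the same kernel. On the generators above, $\iota_w^{-1}$ is conjugation by $n_w^{-1}$, which gives the last statement.
\end{proof}

We write ${}^w\pi'$ for the transport of a representation $\pi'$ of $L_{J'}$ along $\iota_w$. Given $J$ and $J'$, let $\calh_w\subseteq\calh$ consist of the functions with support in $P_Jn_wP_{J'}$.

\begin{lemma}\label{lem:mackey}
Let $(J,e)$ and $(J',e')$ be basic pairs, with representations $\pi$ and $\pi'$. Then
\[
 e\calh e'=\bigoplus_{w\in W(J,J')}e\calh_we' \qquad\text{and}\qquad e\calh_we'\cong\Hom_{L_J}(\pi,{}^w\pi').
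\]
\end{lemma}

\begin{proof}
Let $w$ have minimal length in $W_JwW_{J'}$. The space $e\calh_we'$ is spanned by the elements $e\,p\,n_w\,p'e'$ with $p\in P_J$ and $p'\in P_{J'}$. Choose $\omega,\omega'\in C$ with $I(\omega)=J$ and $I(\omega')=J'$. The function $ep$ is right invariant under $U_{\omega,0}$, and $n_wp'e'$ is left invariant under $U_{w\omega',0}$. By Lemma~\ref{lem:factor} we may insert $e_{z,0}$ between them, for any $z\in[\omega,w\omega']$.

Suppose that $W_J$ does not fix $w\omega'$, and take $z\neq\omega$ close to $\omega$. By Lemma~\ref{lem:segment}, $U_{z,0}$ is conjugate in $P_J$ to $U^K$ for some $K\subsetneq J$. Primitivity of $\pi$ gives $e_{z,0}\,p^{-1}e=0$. Taking adjoints we get $e\,p\,e_{z,0}=0$, so $e\calh_we'=0$. By symmetry, $e\calh_we'\neq 0$ forces $W_J=wW_{J'}w^{-1}$. As $w$ is minimal, this means $w\in W(J,J')$, see~\cite[Lemma~2.25]{AB}.

For such $w$, Lemma~\ref{lem:iota} identifies $U^J\backslash P_Jn_wP_{J'}/U^{J'}$ with $L_J$, where $L_{J'}$ acts on the right through $\iota_w$. Hence $e\calh_we'\cong e\calh(L_J)\iota_w(e')=\Hom_{L_J}(\pi,{}^w\pi')$.
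\end{proof}

A \emph{datum} is a triple $(J,I(x),\sigma)$, where $J\subseteq S$ and $(x,\sigma)$ is a primitive pair for $L_J$. It has a depth, and it defines a finitely generated projective representation $\cind_{P_J}^G\pi(x,\sigma)$ of $G$. Two data are \emph{linked} if there is a non-zero map between their representations. By taking adjoints one sees that the direction of the map does not matter. A \emph{series} is a class of the equivalence relation generated by linkage.

\begin{proposition}\label{prop:blocks}
Each series is finite, and the cardinality of $J$ is constant on it. The category of representations of $G$ is the product, over all series, of the subcategories generated by their representations. Each of these factors is a finite product of indecomposable blocks with finitely generated projective generators. For each compact open subgroup only finitely many blocks contain a representation with a non-zero fixed vector.
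\end{proposition}

\begin{proof}
Consider linked data. By Lemma~\ref{lem:mackey} there are $w\in W(J,J')$ and a non-zero map $\pi(x,\sigma)\to{}^w\pi(x',\sigma')$. So the target has a non-zero $U_x$-fixed vector. Since $x'$ is optimal for $\pi(x',\sigma')$, we get $\varphi(x')\leq\varphi(x)$. By symmetry the depths agree. So each series is finite by Proposition~\ref{prop:primitive}(a).

Let $V\neq 0$, and let $J$ be minimal with $V^{U^J}\neq 0$. Then $V^{U^J}$ is a primitive representation of $L_J$. By Proposition~\ref{prop:primitive}(a) and Frobenius reciprocity, $V$ receives a non-zero map from the representation of some datum. These finitely generated projectives therefore generate the category. There are no maps between different series, so the category is the asserted product. Each factor is generated by the finite sum $R$ of the representations in its series.

Normalize the Haar measure so that $B$ has volume one. Evaluation at the unit is a trace on $\calh$ and induces $\tau\colon\Kgroup_0(\calh)\to\IC$. It is positive on non-zero finitely generated projective modules, because it is a faithful positive trace on the corresponding corners of the reduced group C$^*$-algebra. By~\eqref{eq:assembly}, the group $\Kgroup_0(\calh)$ is generated by the classes of $\cind_{P_J}^G\rho$ with $J$ spherical and $\rho$ irreducible. On such a class $\tau$ has the value $\dim\rho/[P_J:B]$.

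So the image of $\tau$ is discrete, and the number of non-zero summands in a direct sum decomposition of $R$ is bounded. Hence the factor generated by $R$ is a finite product of indecomposable ones. The last statement holds because $\cind_H^G\IC$ is finitely generated for $H$ compact open.
\end{proof}

To describe the factors we use a theorem of Deodhar~\cite[Sec.~5]{Deodhar}, see also~\cite[Sec.~2]{BH}. Let $s\in S\setminus J$, and suppose that the component $M$ of $J\cup\{s\}$ containing $s$ is spherical. Put $v[s,J]=w_Mw_{M\setminus\{s\}}$, the product of the longest elements. It maps $\Pi_J$ to a set of simple roots, and its inverse is again of this form. The theorem says that every $w\in W(J,J')$ can be written as
\begin{equation}\label{eq:deodhar}
 w=v[s_m,J_m]\cdots v[s_1,J_1],
\end{equation}
where $J_1=J'$, $\Pi_{J_{k+1}}=v[s_k,J_k]\Pi_{J_k}$, and the lengths of the factors add up. In particular $1$ and $v[s,J]$ are the only elements of $W_{J\cup\{s\}}$ that map $\Pi_J$ to a set of simple roots.

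\begin{lemma}\label{lem:basis}
Consider basic pairs whose representations are irreducible. Let $w\in W(J,J')$ with ${}^w\pi'\cong\pi$. Then $e\calh_we'$ is spanned by one element $T_w$, and $T_w$ defines an isomorphism $\calh e\to\calh e'$. For composable $w,w'$ with $\ell(ww')=\ell(w)+\ell(w')$ we have $T_wT_{w'}\in\IC^\times T_{ww'}$.
\end{lemma}

\begin{proof}
The space is one-dimensional by Lemma~\ref{lem:mackey}. Let $w'\in W(J',J'')$ with $\ell(ww')=\ell(w)+\ell(w')$. For $u\in W_{J'}$ the element $w'^{-1}uw'\in W_{J''}$ has the same length as $u$. So $\ell(wuw')=\ell(w)+\ell(u)+\ell(w')$. This gives $P_Jn_wP_{J'}n_{w'}P_{J''}=P_Jn_{ww'}P_{J''}$, and therefore $T_wT_{w'}\in\IC T_{ww'}$.

By~\eqref{eq:deodhar} it remains to show that $T_v$ is invertible for $v=v[s,J']$. The element $T_v^*T_v$ is supported in $P_{J'\cup\{s\}}$ and has a positive value at the unit. By Lemma~\ref{lem:mackey} it is the sum of $ae'$, with $a>0$, and of an element of $e'\calh_ve'$. The second summand vanishes unless $J=J'$ and $\pi\cong\pi'$. In that case we may take $e=e'$, and the summand is $bT_v$ for some $b\in\IC$. In both cases $T_v$ has a left inverse. The same argument for $T_vT_v^*$ gives a right inverse.
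\end{proof}

For an irreducible representation $\pi$ of $L_J$ put $W(J,\pi)=\{w\in W(J,J) \mid {}^w\pi\cong\pi\}$.

\begin{proposition}\label{prop:component}
Suppose that $J$ has no affine component, and let $\pi=\calh(L_J)e$ lie in $\Prim(L_J)$. The representations $V$ that are generated by $eV$ form one of the factors in Proposition~\ref{prop:blocks}. Two pairs $(J,\pi)$ and $(J',\pi')$ give the same factor if and only if ${}^w\pi'\cong\pi$ for some $w\in W(J,J')$.

The functor $V\mapsto eV$ identifies this factor with the category of modules over
\[
 e\calh e=\bigoplus_{w\in W(J,\pi)}\IC T_w .
\]
The $T_w$ are invertible and multiply as in Lemma~\ref{lem:basis}. Admissible representations correspond to finite dimensional modules.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:primitive}(b), $\pi$ comes from a datum. By Lemmas~\ref{lem:mackey} and~\ref{lem:basis}, the data linked to it are the stated ones, and their representations are all isomorphic to $\calh e$. So $\calh e$ is a projective generator of the factor.

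If $V$ is admissible, then $eV$ is finite dimensional. Conversely, let $H$ be compact open. The component of $\cind_H^G\IC$ in our factor is a quotient of $(\calh e)^m$ for some $m$. So $\dim V^H\leq m\dim eV$.
\end{proof}

We turn to cuspidal representations, where affine components are allowed again. For a unimodular td-group, cuspidal representations are semisimple and projective. The irreducible ones are admissible and are generated by a self-adjoint idempotent of the Hecke algebra, namely a normalized matrix coefficient; see~\cite[2.40--2.44]{BZ}.

\begin{proposition}\label{prop:cuspidal}
Every irreducible cuspidal representation $V$ of $G$ is compactly induced from some $P_I$, where $I$ has no component of indefinite type.
\end{proposition}

\begin{proof}
Let $J$ be minimal with $V^{U^J}\neq 0$. Then $V^{U^J}$ is a primitive cuspidal representation of $L_J$. An irreducible summand $\pi$ gives a basic pair $(J,e)$ with $eV\neq 0$. The space $eV$ is finite dimensional, so $ege$ acts as zero on $V$ for all $g$ outside a compact set. Hence all but finitely many $T_w$ act as zero on $eV$. They are invertible by Lemma~\ref{lem:basis}, so $W(J,\pi)$ is finite.

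Write $J=J_\infty\sqcup J_0$, where $J_\infty$ is the union of the infinite components. Let $J^\perp$ be the set of elements of $S\setminus J_\infty$ that commute with all elements of $J_\infty$. For $w\in W(J,J)$, all sets $J_k$ in~\eqref{eq:deodhar} have the same infinite components, and all factors lie in $W_{J^\perp}$. So $F=W(J,\pi)W_{J_0}$ is a finite subgroup of $W_{J^\perp}$.

By~\cite[Prop.~2.87]{AB} there are $u\in W_{J^\perp}$ and a spherical $K_0\subseteq J^\perp$ with $uFu^{-1}\subseteq W_{K_0}$. We may choose $u$ of minimal length in $W_{K_0}uW_{J_0}$. Then $u\Pi_{J_0}\subseteq\Pi_{K_0}$ by~\cite[Lemma~2.25]{AB}. By Lemma~\ref{lem:basis} we may replace $(J,\pi)$ by its transport under $u$. So we can assume $J_0\subseteq K_0$ and $W(J,\pi)\subseteq W_{K_0}$.

Put $K=J_\infty\cup K_0$. Then $e\calh e=e\calh(P_K)e$ is a finite dimensional C$^*$-algebra. Let $e_1$ be a minimal projection in it with $e_1V\neq 0$. The projective representation $V$ is a quotient of $\calh e_1$, which is indecomposable. So
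\[
 V\cong\calh e_1=\cind_{P_K}^G\tau \quad\text{with}\quad \tau=\calh(P_K)e_1 .
\]
Here $\tau$ is an irreducible representation of $L_K$ and a summand of $\cind_{P_J}^{P_K}\pi$.

Since $P_K=P_{K_0}P_J$, the subspaces $g\pi$ with $g\in P_{K_0}$ span $\cind_{P_J}^{P_K}\pi$. For $i\in J_\infty$ the group $U^{K\setminus\{i\}}$ is normalized by $P_{K_0}$. It has no non-zero fixed vector in $\pi$, because $U^{K\setminus\{i\}}U^J=U^{J\setminus\{i\}}$. So $\tau$ is positive along $J_\infty$.

Now apply Lemmas~\ref{lem:existence}(a) and~\ref{lem:optimal}(b) to $L_K$, with $S'$ the union of the indefinite components of $K$. They show that $\tau$ is compactly induced from $P_I$, where $I$ is the union of $K\setminus S'$ and a spherical subset of $S'$.
\end{proof}

\section{K-theory}\label{sec:K}

In this section $A$ is indecomposable of indefinite type and $S'=S$. Let $\cals$ be the poset of spherical subsets of $S$, and $\calp$ the poset of proper subsets. All diagrams of spectra below arise by applying $\bfK$ to inclusions of subalgebras of $\calh(G)$. For a profinite group $H$ we have $\Kgroup_n(\calh(H))=R(H)\otimes\Kgroup_n(\IC)$, where $R(H)$ is the representation ring. Under this identification our inclusions act by inflation and induction.

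Let $\calo$ be $\cals$ or $\calp$, and let $I\subseteq S$. The map $J\mapsto J\cap I$ from $\calo$ to $\{J\in\calo \mid J\subseteq I\}$ is right adjoint to the inclusion. It is therefore homotopy cofinal.

\begin{lemma}\label{lem:collapse}
Let $F$ be a diagram of abelian groups over $\calo$. Let $0=F_0\subseteq F_1\subseteq\cdots$ be subdiagrams with union $F$, such that $\overline F_m=F_m/F_{m-1}$ consists of free abelian groups. Suppose there are $I_m\in\calo$ such that $\overline F_m(J\cap I_m)\to\overline F_m(J)$ is bijective for all $J\in\calo$.

Then for every abelian group $\Lambda$ the higher derived colimits of $F\otimes\Lambda$ vanish. The colimit is filtered with successive quotients $\overline F_m(I_m)\otimes\Lambda$.
\end{lemma}

\begin{proof}
By cofinality we may restrict $\overline F_m\otimes\Lambda$ to the poset of subsets of $I_m$, which has a largest element. The statement follows by induction on $m$ and passage to the union.
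\end{proof}

Let $J\in\cals$. Let $R_0(P_J)\subseteq R(P_J)$ be spanned by the irreducible representations that are not positive along $S$, and let $\calh_0(P_J)$ be the corresponding direct factor of $\calh(P_J)$. Every constituent of an induced representation contains the inducing irreducible representation. So these subalgebras form a diagram over $\cals$. For $K\in\calp$ put
\[
 \calh_{J,K}=\calh(P_{J\cap K}/U^K).
\]
This algebra is contained in both $\calh_0(P_J)$ and $\calh(L_K)$, and it increases with $J$ and $K$.

\begin{lemma}\label{lem:zero}
For $J\in\cals$ the map $\hocolim_{K\in\calp}\bfK(\calh_{J,K})\to\bfK(\calh_0(P_J))$ is an equivalence.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:optimal} with $r=0$. Average an interior point of $\calt^*$ over the finite group $W_J$. This gives a $W_J$-invariant linear form $\lambda$ that is positive on $C\setminus\{0\}$. Let $Z$ be the simplex $C\cap\{\lambda=1\}$, and let $f$ be a $W_J$-invariant positive definite quadratic form on $E$. Then $(Z,f)$ is strictly $J'$-convex for all $J'\subseteq J$.

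Let $\tau$ be an irreducible representation of some $P_{J'}$ with $J'\subseteq J$, and suppose that it is not positive along $S$. The set of $y\in Z$ with $\tau^{U^{I(y)}}\neq 0$ is a non-empty union of closed faces. So $\tau$ has an optimal point. It is unique, and it is the minimizer of $f$ on some closed face. List these finitely many minimizers as $y_1,y_2,\dots$ with $f(y_m)$ non-decreasing, and put $I_m=I(y_m)\in\calp$.

Let $F(K)=R(P_{J\cap K}/U^K)$. Let $F_m(K)$ be spanned by the irreducible representations whose optimal point is among $y_1,\dots,y_m$, and filter $R_0(P_J)$ in the same way. A constituent of a representation induced from $\tau$ either has the same optimal point as $\tau$, or one with a smaller value of $f$. So induction respects the filtrations.

By Lemma~\ref{lem:optimal}(b), the group $\overline F_m(K)$ has a basis consisting of the representations induced from those irreducible $\sigma$ of $P_{J\cap K\cap I_m}$ that have optimal point $y_m$ and are trivial on $U^K$. Such $\sigma$ are also trivial on $U^{I_m}$, hence on $U^KU^{I_m}=U^{K\cap I_m}$. So they form the basis of $\overline F_m(K\cap I_m)$, and Lemma~\ref{lem:collapse} applies.

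Again by Lemma~\ref{lem:optimal}(b), induction maps $\overline F_m(I_m)$ isomorphically onto the $m$-th quotient of $R_0(P_J)$. Thus the spectral sequence of the homotopy colimit collapses, and the map is bijective on homotopy groups.
\end{proof}

\begin{lemma}\label{lem:positive}
Let $X$ be the homotopy colimit over $J\in\cals$ of the cofibers of the maps $\bfK(\calh_0(P_J))\to\bfK(\calh(P_J))$. For each primitive pair $(x,\sigma)$, the representation $\sigma$ defines a map $\bfK(\IC)\to\bfK(\calh(P_{I(x)}))\to X$. Together these maps form an equivalence $\bigvee_{(x,\sigma)}\bfK(\IC)\to X$.
\end{lemma}

\begin{proof}
Now optimal points refer to $(D,\varphi)$ and $r=1$. The group $F(J)=R(P_J)/R_0(P_J)$ has as a basis the irreducible representations that are positive along $S$. By Lemma~\ref{lem:existence} these are exactly the irreducible representations with an optimal point, and this point is unique.

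By Lemma~\ref{lem:optimal}(b), such a representation with optimal point $x$ is induced from an irreducible representation $\sigma$ of $P_{J\cap I(x)}/U_x$, which determines $x$. By Lemma~\ref{lem:existence}(a) and~(c), only finitely many $\sigma$ occur with $\varphi(x)\leq t$. So all optimal points that occur, for all $J$, can be listed as $x_1,x_2,\dots$ with $\varphi(x_m)$ non-decreasing.

Filter $F$ by optimal points as in the previous proof. By Lemma~\ref{lem:optimal}(b), the hypothesis of Lemma~\ref{lem:collapse} holds with $I_m=I(x_m)\in\cals$. The basis of $\overline F_m(I_m)$ consists of those $\sigma$ for which $(x_m,\sigma)$ is a primitive pair. So the spectral sequence for $X$ collapses, and the map is bijective on homotopy groups.
\end{proof}

Combining the two lemmas with~\eqref{eq:assembly} gives the formula.

\begin{proposition}\label{prop:K}
The inclusions $\calh(L_K)\subseteq\calh(G)$ and the projective modules in $\Prim(G)$ induce an equivalence
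\[
 \hocolim_{K\in\calp}\bfK(\calh(L_K))\vee\bigvee_{\Prim(G)}\bfK(\IC)\to\bfK(\calh(G)).
\]
\end{proposition}

\begin{proof}
Fix $K\in\calp$. By cofinality and~\eqref{eq:assembly} for the group $L_K$, the map from $\hocolim_{J\in\cals}\bfK(\calh_{J,K})$ to $\bfK(\calh(L_K))$ is an equivalence. We interchange the two homotopy colimits and use Lemma~\ref{lem:zero}. This gives equivalences
\[
 \hocolim_{K\in\calp}\bfK(\calh(L_K)) \xleftarrow{\;\simeq\;} \hocolim_{(J,K)\in\cals\times\calp}\bfK(\calh_{J,K}) \xrightarrow{\;\simeq\;} \hocolim_{J\in\cals}\bfK(\calh_0(P_J)),
\]
which are compatible with the maps to $\bfK(\calh(G))$. By~\eqref{eq:assembly} for $G$, the cofiber of the map from the right hand term to $\bfK(\calh(G))$ is $X$. Now apply Lemma~\ref{lem:positive} and Proposition~\ref{prop:primitive}(b).
\end{proof}

All spectra involved are connective by~\eqref{eq:assembly}. This yields the formula for $\Kgroup_0$ in Theorem~\ref{thm:K}.

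\section{Kac-Moody groups}\label{sec:KM}

Let $k$ be a field with $q$ elements and of characteristic $p$. Let $G=\mathfrak G^{pma}(k)$ be the maximal Kac-Moody group of Mathieu and Rousseau attached to a Kac-Moody root datum with matrix $A$. This is the scheme theoretic completion considered in~\cite{BLW}. We use the following results from~\cite[Sec.~3]{Rousseau} and~\cite[Sec.~8.5]{Marquis}.

The group $G$ has a BN-pair with Weyl group $W$, where $B=T\ltimes U$, the group $T$ is finite, and $[P_{\{s\}}:B]=q+1$ for $s\in S$. Choose integral bases of the positive root spaces, and order their union by increasing height. Every element of the pro-$p$ group $U$ is a unique ordered product $\prod_b[\exp](\lambda_bb)$ of twisted exponentials, where $b$ runs through the basis and $\lambda_b\in k$.

For closed $\Psi\subseteq\Delta^+$, the products with $\lambda_b=0$ whenever the degree of $b$ is not in $\Psi$ form a closed subgroup $U_\Psi$. It is normal in $U$ if $\Psi$ is an ideal. The subgroups $U_{\{\hgt>n\}}$ are compact open in $G$ and form a neighborhood basis of the unit. Finally $n_wU_\Psi n_w^{-1}=U_{w\Psi}$ whenever $w\Psi\subseteq\Delta^+$.

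\begin{proposition}\label{prop:KM}
The subgroups $U_\Psi$ form a root filtration of $G$.
\end{proposition}

\begin{proof}
Conditions~\ref{R:normal} and~\ref{R:conj} have just been recalled. By uniqueness of the coordinates, $U_\Psi\cap U_{\Psi'}=U_{\Psi\cap\Psi'}$, and the same holds for the images in $U/U_{\{\hgt>n\}}$. The image of $U_\Psi$ has order $\prod q^{\mult\alpha}$, where $\alpha$ runs through the roots in $\Psi$ of height at most $n$. Suppose that $\Psi\cup\Psi'$ is closed. Then $U_\Psi U_{\Psi'}$ is contained in $U_{\Psi\cup\Psi'}$, and their images have the same cardinality for every $n$. Both sets are compact, so they agree. This proves~\ref{R:lattice}.

The set $\Delta^+\setminus w\Delta^+$ consists of $\ell(w)$ real roots. So $TU_{\Delta^+\cap w\Delta^+}$ has index $q^{\ell(w)}$ in $B$. By~\ref{R:conj} it is contained in $B\cap n_wBn_w^{-1}$, which has the same index. This proves~\ref{R:cap}.
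\end{proof}

\subsection*{Primitive representations are abundant}
Let $A$ be indecomposable of indefinite type, and let $\beta\in Q$ lie in the set~\eqref{eq:antidominant}. Then $\beta$ is an imaginary root~\cite[Thm.~5.4]{Kac} and an interior point of $\calt^*$. So $\varphi$ has a unique minimizer $x$ on $\calt^\circ\cap\{\beta\leq 1\}$, and $\beta(x)=1$. As $\beta(y)\leq\beta(wy)$ for $y\in C$, we have $x\in C$. The differential of $\varphi$ at $x$ is a non-zero multiple of $\beta$ and is fixed by the stabilizer of $x$. Hence $I(x)=\emptyset$.

Let $\Psi$ be the ideal $\{\alpha \mid \alpha(x)>1\}\cup\{\beta\}$. Let $\sigma$ be an irreducible representation of $B/U_x$ that is non-trivial on the normal subgroup $U_\Psi/U_x$. If $z\in D$ and $\varphi(z)<\varphi(x)$, then $\beta(z)>1$. So $U_\Psi\subseteq U_zU_x$, and $\sigma^{U_z}=0$. Thus $(x,\sigma)$ is a primitive pair, and $\cind_B^G\sigma$ is irreducible and cuspidal.

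These $\sigma$ make up the proportion $1-q^{-\mult\beta}$ of the regular representation of $B/U_x$. Passing to multiples of $\beta$ gives arbitrarily large depth. In particular $\Prim(G)$ is infinite.

\subsection*{Spherical Levi factors}
Suppose in addition that all proper subsets of $S$ are spherical. This holds in compact hyperbolic type and in rank two. Then all but finitely many blocks consist of the multiples of a single cuspidal representation induced from a compact subgroup. The remaining ones are described by Proposition~\ref{prop:component} in terms of cuspidal representations of the finite groups $L_J$.

For example, let $A$ have rank two with $a_{12}a_{21}>4$, and let $q=2$. Then $T$ is trivial, and both rank one Levi factors are the symmetric group on three letters. Theorem~\ref{thm:K} gives
\[
 \Kgroup_n(\calh(G))\cong\Kgroup_n(\IC)^5\oplus\bigoplus_{\Prim(G)}\Kgroup_n(\IC).
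\]

\subsection*{Other completions}
If $G_0$ is a compact normal subgroup of $G$, the representations of $G/G_0$ form a direct factor of those of $G$. So Theorems~\ref{thm:main} and~\ref{thm:indefinite} pass to the image of $G$ in the automorphism group of its building. If $p>|a_{ij}|$ for all $i\neq j$, then the minimal Kac-Moody group is dense in $G$, see~\cite[Sec.~6]{Rousseau}, and this image is the geometric completion. For smaller $p$ our arguments do not cover the geometric completion.

\end{document}
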